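\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}

\def\R{{\mathbb R}}
\def\1{{\bf 1}}
\def\tr{{\rm Tr}}
\def\eps{\varepsilon}
\def\cN{{\mathcal N}}
\def\cK{{\mathcal K}}
\def\cE{{\mathcal E}}
\def\cG{{\mathcal G}}
\def\cI{{\mathcal I}}
\def\cJ{{\mathcal J}}
\def\cR{{\mathcal R}}
\def\cX{{\mathcal X}}
\def\DD{{\bf D}}
\def\sH{{\mathsf H}}
\def\sT{{\mathsf T}}
\def\sw{{\mathsf w}}
\def\fa{{\mathfrak a}}
\def\fe{{\mathfrak e}}
\def\ff{{\mathfrak f}}
\def\fg{{\mathfrak g}}
\def\bx{{\bf x}}
\def\by{{\bf y}}
\def\la{\langle}
\def\ra{\rangle}
\def\Re{{\rm Re}\,}
\def\Im{{\rm Im}\,}
\def\step#1{\noindent\underline{\em #1}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\parskip=8pt

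\title[The GP hierarchy beyond blowup]
{On the mean field limit beyond the blowup time of the focusing Gross-Pitaevskii hierarchy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study $N$ bosons in $\R^2$ with an attractive pair interaction of range $N^{-\beta}$.
Their evolution is global in time, while the limiting Gross-Pitaevskii (GP) hierarchy can blow up.
We determine the limit $N\to\infty$ after the blowup time, for factorized initial data
which collapse simultaneously at two distant points. There is a sharp transition at $\beta=\frac13$.
For $0<\beta<\frac13$, the limit is factorized on both sides of the singularity.
For $\frac13<\beta<\frac25$, it is factorized before the singularity, and afterwards it is an explicit
non-factorized solution of the GP hierarchy, in which the two halves of the gas have a uniformly
distributed relative phase. Thus propagation of chaos fails in finite time,
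and the condensate fraction jumps from $1$ to $\frac12$.
\end{abstract}

\maketitle

\section{Introduction}

The nonlinear Schr\"odinger equation (NLS) is the effective equation of motion of a Bose-Einstein
condensate. In the derivation of Erd\H{o}s, Schlein and Yau \cite{esy}, the marginal density matrices
of $N$ bosons are shown to converge to a solution of the Gross-Pitaevskii (GP) hierarchy, and this
solution is shown to be unique; see also \cite{kiscst,klma}. It follows that factorized initial data
stay factorized in the limit. This property is known as propagation of chaos.

Chen and Pavlovi\'c \cite{chpa} studied the GP hierarchy as an evolution equation in its own right,
allowing for attractive interactions and non-factorized states. They obtained local wellposedness,
lower bounds on blowup rates, and pseudoconformal invariance in the $L^2$-critical cases.
Blowup for negative energy and finite variance was proved in \cite{chpatz}. This leads to two questions.
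Is the focusing hierarchy the limit of a many-body system? If so, what does this system, whose
evolution is linear and global, do once the hierarchy has blown up?

In two dimensions, the first question was answered for weak attraction in \cite{chho,jepi,nana}.
Bo{\ss}mann, Dietze and Nam \cite{bodina} answered it for arbitrary attraction, up to the blowup time;
see also \cite{re}. Concerning the second question, it is known that the kinetic energy per particle
becomes unbounded as the blowup time is approached, \cite{bodina,misc}. We are not aware of an earlier
result which identifies the limit after that time.

We answer the second question for the two-point blowup solutions constructed by Merle \cite{me1}.
For an interaction of range $N^{-\beta}$, we prove the following.
\begin{enumerate}
\item
For $0<\beta<\frac25$, $\beta\neq\frac13$, all marginals converge in trace norm after the blowup time.
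No mass is lost, and the limit is again a regular solution of the GP hierarchy.
\item
If $\beta<\frac13$, the limit is factorized. The condensate survives the collapse.
\item
If $\beta>\frac13$, the limit is the uniform average of a circle of factorized solutions. The gas is
no longer described by any one-particle wave function.
\end{enumerate}
In particular, non-factorized solutions as considered in \cite{chpa} are produced dynamically from exact
product states. Moreover, many-body systems with the same limiting hierarchy and the same initial data
can select different continuations.

For the NLS itself, Merle \cite{me2} showed that global solutions approximating a minimal mass blowup
solution can re-emerge with an arbitrary phase; see also Fibich and Klein \cite{fikl}.
That effect is deterministic, and it leaves the relative phase of two identical bubbles unchanged.
The effect found here is caused by quantum fluctuations of the particle number. It is an instantaneous
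version of the phase diffusion described by Lewenstein and You \cite{leyo}.

The proof must follow the $N$-body state down to the length $N^{-\beta/2}$, where the usual Gronwall
factor is $\exp(CN^{\beta/2})$, and through a regime in which there is no single condensate to expand
around. We use a many-body Lyapunov operator which is insensitive to the relative phase. It is modelled
on the energy-Morawetz functional of Rapha\"el and Szeftel \cite{rasz}. The scale of the bubbles follows
a reduced equation of the type derived formally in \cite{fipa}. We truncate the number of excitations
as in \cite{bodina,nana}, and we use coherent states in finitely many modes as in \cite{lenaro}. The law
of the phase is then read off from a family of almost conserved $N$-body observables.

\subsection*{Organization of the paper}
Section \ref{sec-main} contains the main theorem, and Section \ref{sec-trunc} introduces the truncated
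dynamics. In Section \ref{sec-reg}, we treat the times away from the singularity.
In Section \ref{sec-coll}, we prove energy bounds through the collapse, and in Section \ref{sec-phase}
we determine the relative phase. The proof is completed in Section \ref{sec-proof}.
The Appendix contains bounds on the interaction, and the construction of the blowup solutions.

\section{The model and the main results}\label{sec-main}

Let $Q$ be the positive radial $H^1$ solution of $-\Delta Q+Q=Q^3$ on $\R^2$. We write $\|\cdot\|$ for
$L^2$ norms and operator norms, and we set $M:=\|Q\|^2$ and $g:=2M$.
Let $w\in C_c^\infty(\R^2)$ be radial and nonnegative, with $\int w=1$, and let
$w_\eps:=\eps^{-2}w(\cdot/\eps)$. On the symmetric subspace of $L^2(\R^{2N})$, we consider
\begin{equation}
H_N:=\sum_{j=1}^N(-\Delta_{x_j})-\frac gN\sum_{i<j}w_\eps(x_i-x_j)\,,\qquad \eps=N^{-\beta}\,.
\end{equation}
For all values of $\beta$ considered here, the limiting equation is the focusing cubic GP hierarchy
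\begin{equation}\label{gp}
i\partial_t\gamma^{(k)}=\sum_{j=1}^k[-\Delta_{x_j},\gamma^{(k)}]
-g\sum_{j=1}^k\tr_{k+1}[\delta(x_j-x_{k+1}),\gamma^{(k+1)}]\,.
\end{equation}
It has the factorized solutions $|\phi\ra\la\phi|^{\otimes k}$, where $u=\sqrt g\,\phi$ solves
\begin{equation}\label{nls}
i\partial_tu=-\Delta u-|u|^2u\,.
\end{equation}
Fix $\bx_1,\bx_2\in\R^2$, and let $R:=|\bx_1-\bx_2|$. The pseudoconformal symmetry yields the solutions
\[
S_j(t,x):=\frac1{|t|}\,Q\Big(\frac{x-\bx_j}{|t|}\Big)\,e^{i|x-\bx_j|^2/(4t)-i/t}\,,\qquad t\neq0\,.
\]
We use the scaled Sobolev norms $\|f\|_{k,t}:=\|(1-t^2\Delta)^{k/2}f\|$. The following is a version
of Merle's theorem \cite{me1}. Its short proof is recalled in the Appendix.

\begin{proposition}\label{prp-merle}
For $R$ large, there are solutions $u_\theta$ of \eqref{nls} on $0<|t|\leq1$, depending continuously on
$\theta\in\R/2\pi\mathbb Z$, such that $\|u_\theta\|^2=g$ and
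\begin{equation}\label{merle}
\|u_\theta(t)-S_1(t)-e^{i\theta}S_2(t)\|_{6,t}\leq e^{-R/(2|t|)}\,.
\end{equation}
They are uniquely determined by \eqref{merle}.
\end{proposition}

We set $\phi_\theta:=u_\theta/\sqrt g$. The initial time is $t=-1$, and the blowup time is $t=0$.

\begin{theorem}\label{thm-main}
Let $0<\beta<\frac25$, $\beta\neq\frac13$, and let $R\geq R_0(\beta,w)$ be sufficiently large.
Let $\gamma_N^{(k)}(t)$ be the $k$-particle marginals of
\[
\Psi_N(t):=e^{-i(t+1)H_N}\,\phi_0(-1)^{\otimes N}\,.
\]
Then, for all $k$ and all $0<|t|\leq1$, the limit $\gamma^{(k)}(t)=\lim_{N\to\infty}\gamma_N^{(k)}(t)$
exists in trace norm. It is given as follows.
\begin{itemize}
\item[(i)] If $t<0$, then $\gamma^{(k)}(t)=|\phi_0(t)\ra\la\phi_0(t)|^{\otimes k}$.
\item[(ii)] If $t>0$ and $\beta<\frac13$, then $\gamma^{(k)}(t)=|\phi_0(t)\ra\la\phi_0(t)|^{\otimes k}$.
\item[(iii)] If $t>0$ and $\beta>\frac13$, then
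\begin{equation}\label{mix}
\gamma^{(k)}(t)=\frac1{2\pi}\int_0^{2\pi}|\phi_\theta(t)\ra\la\phi_\theta(t)|^{\otimes k}\,d\theta\,.
\end{equation}
\end{itemize}
The same holds for all normalized bosonic initial data such that
\begin{equation}\label{data}
\tr\big((1-\Delta)\,q_0\,\gamma_N^{(1)}(-1)\,q_0\big)\leq C/N\,,\qquad
q_0:=1-|\phi_0(-1)\ra\la\phi_0(-1)|\,.
\end{equation}
\end{theorem}

Part (i) is contained in \cite{bodina}. By linearity, \eqref{mix} solves \eqref{gp}. On compact
subintervals of $(0,1]$, it lies in the spaces $\mathcal H^\alpha_\xi$ of \cite{chpa} for $\alpha\leq6$
and small $\xi$. Inserting \eqref{merle} into \eqref{mix}, and using
$|\la S_1,S_2\ra|\leq Ce^{-R/(2t)}$, we obtain the following.

\begin{corollary}
For $\frac13<\beta<\frac25$, the largest eigenvalue of $\gamma_N^{(1)}(t)$ converges to $1$ if $-1\leq t<0$,
and to $\frac12+O(e^{-R/(2t)})$ if $0<t\leq1$. Hence, after the blowup time, $\gamma_N^{(1)}(t)$ stays
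at a positive distance from all pure states.
\end{corollary}

\begin{remark}
The exponent $\frac13$ can be understood heuristically as follows. The finite range of the interaction
reverses the collapse at the length $\lambda_0\sim\eps^{1/2}$. A bubble with excess mass $\delta$
acquires an additional phase of order $\delta\lambda_0^{-3}$. In a product state,
$\delta\sim N^{-1/2}$, so that this phase is of order $N^{(3\beta-1)/2}$.
\end{remark}

\begin{remark}
The theorem concerns a special, non-generic type of blowup. We make no claim about log-log blowup,
about $\beta=\frac13$, or about $\beta\geq\frac25$. The bound $\frac25$ arises because we treat the
dependence of the phase on $\delta$ as linear.
\end{remark}

\section{Notation and the truncated dynamics}\label{sec-trunc}

We fix $\kappa>0$, sufficiently small depending on $\beta$ and $w$, and we set
\[
\hbar:=g/N\,,\qquad r:=N^{-\kappa}\,,\qquad \tau:=(\kappa\log N)^{-1}\,.
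\]
We write $X\preceq Y$ if $X\leq N^{C\kappa}Y$ for all sufficiently large $N$, where the number $C$ in
the exponent depends only on $\beta$ and $w$. Constants and powers of $\log N$ are absorbed by this notation.

To a symbol $\cR(v)=\la v^{\otimes k},Ov^{\otimes k}\ra$ we associate the operator
$\widehat\cR:=\hbar^k\sum O_{i_1\dots i_k}$, summed over distinct indices. Equivalently, $v(x)$ is replaced
by an annihilation operator $a_x$, with $[a_x,a_{x'}^*]=\hbar\,\delta(x-x')$, and the result is normal
ordered. Note that $\int a_x^*a_x\,dx=g$. We write $\la\cR\ra$ for the expectation of $\widehat\cR$ in the
vector under consideration.

We have $\hbar H_N=\widehat E$, where $E(v):=\|\nabla v\|^2-\frac12\int(w_\eps*|v|^2)|v|^2$ is the energy of
the Hartree equation
\begin{equation}\label{hartree}
i\partial_tv=-\Delta v-(w_\eps*|v|^2)v\,.
\end{equation}
For operators, let $\DD:=\partial_t+i[H_N,\,\cdot\,]$. For symbols, let $\DD$ be the total time derivative
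along \eqref{hartree}. The identity $\DD\widehat\cR=\widehat{\DD\cR}$ is exact if $\cR$ is quadratic ($k=1$),
and if $\cR=E$.

Given a finite rank orthogonal projection $P$ on $L^2(\R^2)$, we set
\[
q:=1-P\,,\qquad \cN:=\hbar\sum_jq_j\,,\qquad \1_r:=\1(\cN\leq r^2)\,.
\]
If $P$ projects onto $u$, where $\|u\|^2=g$, and if $O$ is bounded, then
\begin{equation}\label{conc}
\|(\widehat\cR-\cR(u))\Phi\|\leq C_k\|O\|\,\|(\cN+\hbar)^{1/2}\Phi\|\,.
\end{equation}
Indeed, insert $1=P+q$ in every variable. The term without $q$ is $\cR(u)+O(\cN+\hbar)$. Every other term
shifts $\cN$ by at most $k\hbar$, and either it or its adjoint is bounded relative to $\cN^{1/2}$.

Now let the range of $P(t)$ be spanned by orthonormal functions in $C^1_tH^2\cap C^2_tL^2$.
Let $k(t)$ be a symmetric operator, of finite rank or of first order, with $i\dot P=[k,P]$. We define
\[
\widetilde H:=H_N-\sum_jk_j\,,\qquad
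\mathcal W:=\1_r\widetilde H(1-\1_r)+(1-\1_r)\widetilde H\1_r\,.
\]
For fixed $N$, the operator $\mathcal W$ is bounded and $C^1$ in $t$. Therefore the {\em truncated equation}
$i\partial_t\Phi=(H_N-\mathcal W)\Phi$ has a unitary propagator which preserves $H^2$.
Let $0\leq\vartheta\leq1$ be smooth, equal to $1$ on $[0,\frac14]$ and to $0$ on $[\frac12,\infty)$.

\begin{lemma}\label{lm-trunc}
Let $\Phi$ be an $H^2$ solution of the truncated equation with $\|\Phi\|\leq1$, and let $\Phi=\1_r\Phi$ initially.
\begin{itemize}
\item[(a)] We have $\Phi=\1_r\Phi$ at all times. Moreover, $\frac d{dt}\la Y\ra=\la\DD Y\ra$ if
$Y=\widetilde H$, or if $Y$ commutes with $\cN$.
\item[(b)] The vector $\Xi:=\vartheta(\cN/r^2)\Phi$ satisfies $\|\Phi-\Xi\|\leq2r^{-1}\la\cN\ra^{1/2}$ and
\[
\|(\partial_t+iH_N)\Xi\|\leq Cr^{-2}\|(\DD\cN)\Phi\|+C\hbar r^{-4}\|\DD\cN\|\,.
\]
\end{itemize}
\end{lemma}

\begin{proof}
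We have $\DD f(\cN)=i[\widetilde H,f(\cN)]$, and $\widetilde H-\mathcal W$ commutes with $\1_r$.
Hence $\1_r$ is conserved. The difference $\frac d{dt}\la Y\ra-\la\DD Y\ra$ is a multiple of
$\Im\la(1-\1_r)\widetilde H\Phi,Y\Phi\ra$, which vanishes in both cases.

Next, write $\widetilde H=\sum_{|m|\leq2}\widetilde H_m$, where $\widetilde H_m$ shifts $\cN$ by $m\hbar$.
Then $\vartheta(\cN/r^2)\mathcal W=0$, so that
$(\partial_t+iH_N)\Xi=i[\widetilde H,\vartheta(\cN/r^2)]\Phi$. Since
$\DD\cN=-i\hbar\sum m\widetilde H_m$, we have $\hbar\|\widetilde H_m\|\leq\|\DD\cN\|$ for $m\neq0$.
Thus (b) follows from Taylor's formula for $\vartheta$.
\end{proof}

\section{The dynamics away from the blowup time}\label{sec-reg}

Let $[t_1,t_2]$ be $[-1,-\tau]$ or $[\tau,1]$. Let $u=u_\theta^\eps$ solve \eqref{hartree} with
$u(t_1)=u_\theta(t_1)$. In the variable $y=x/|t|$, the norm $\|\cdot\|_{k,t}$ becomes the $H^k$ norm,
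$\eps$ becomes $z=\eps/|t|$, and the energy acquires a factor $t^{-2}$. Moreover, $\|u_\theta\|_{6,t}\leq C$,
uniformly in $R$ and $\theta$. We use that $H^4$ is an algebra, and that
$\|w_z*f-f\|_{H^4}\leq Cz^2\|f\|_{H^6}$. As long as $\|u-u_\theta\|_{4,t}\leq1$, the growth rate of this norm is
at most $Ct^{-2}(\|u-u_\theta\|_{4,t}+z^2)$. Since $e^{C/\tau}=N^{C\kappa}$, it follows that
\begin{equation}\label{hartree-nls}
\|u^\eps_\theta(t)-u_\theta(t)\|_{4,t}\preceq\eps^2\,.
\end{equation}
In this section, $P$ projects onto $u(t)$, and $\cK_\theta(t)$ is the quantization of $\|qv\|_{1,t}^2$.

\begin{proposition}\label{prp-reg}
Let $\|\Psi\|\leq1$ and $\la\Psi,\cK_\theta(t_1)\Psi\ra+\hbar\leq\mathsf k$. For every $t\in[t_1,t_2]$, there is
a vector $\Phi\in H^2$ with $\|\Phi\|\leq1$ such that
\[
\la\Phi,\cK_\theta(t)\Phi\ra\preceq\mathsf k\,,\qquad
\|e^{-i(t-t_1)H_N}\Psi-\Phi\|^2\preceq\mathsf k+\hbar\eps^{-2}\,.
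\]
\end{proposition}

\begin{proof}
By density, we may assume that $\Psi\in H^2$. Let $\mathsf h:=-\Delta-w_\eps*|u|^2$ and
$k:=\mathsf hP+P\mathsf h$. Let $\Phi$ be the truncated solution with initial value $\1_r\Psi$, and let
$G(v):=E(v)-\la v,kv\ra$. For every $t$, the function $u(t)$ is a critical point of $G$ and of $\|qv\|^2$
on the sphere $\|v\|^2=g$. We differentiate this statement in $t$ along a one-parameter family of solutions
of \eqref{hartree}. This shows that $u(t)$ is also a critical point of $\DD G$ and of $\DD\|qv\|^2$.

Let $\cR$ be one of the symbols
\[
t^2(G-\|\nabla qv\|^2)\,,\qquad t^4\DD G=-t^4\DD\la v,kv\ra\,,\qquad t^2\DD\|qv\|^2\,.
\]
We rescale, and insert $v=\alpha u+qv$. Then $\cR$ is a sum of bounded quadratic forms and of monomials as
in Lemma \ref{lm-app}. Here we use that $u$ is bounded in $H^4$.
The terms of order at most one in $qv$ are
\[
c_1|\alpha|^2+c_2|\alpha|^4+\Re\,\overline\alpha\,(1-|\alpha|^2)\la f,qv\ra\,,
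\]
with bounded $c_1,c_2,\|f\|$, because $u$ is a critical point. The quantization of $|\alpha|^2$ is $1-\cN/g$.
Hence these terms contribute $\cR(u)+O(\cN+\hbar)$. Lemma \ref{lm-app} (a), (b) now gives
\[
|\la\cR-\cR(u)\ra|\leq C\la\cK_\theta\ra^{1/2}\la\cN+\hbar\log N\ra^{1/2}
+C\hbar+Cr\log N\,\la\cK_\theta\ra\,.
\]
For a large constant $C_1$, the function $t^2\la G-G(u)\ra+C_1\la\cN\ra+C_1\hbar\log N$ is therefore
comparable to $\la\cK_\theta\ra+\hbar\log N$. By Lemma \ref{lm-trunc} (a), its logarithmic derivative is at
most $Ct^{-2}$. Since $\cK_\theta$ commutes with $\1_r$, this proves the first bound.

With $f_{x}:=w_\eps(\cdot-x)u$, a direct calculation gives
\[
\DD\|qv\|^2=\frac2g\int(|v(x)|^2-|u(x)|^2)\,\Im\big(\overline{\la u,v\ra}\,\la f_x,qv\ra\big)\,dx\,.
\]
By Lemma \ref{lm-app} (c) and \eqref{conc}, we have $\|\DD\cN\|\preceq\eps^{-1}$ and
$\|(\DD\cN)\Phi\|^2\preceq\mathsf k+\hbar\eps^{-2}$. The second bound follows from
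Lemma \ref{lm-trunc} (b) and Duhamel's formula.
\end{proof}

\section{Energy bounds through the collapse}\label{sec-coll}

Throughout this section and the next, $|t|\leq\tau$.

\step{(1) The moving frame}

We define
\[
\cI(U):=\|yU\|^2\,,\qquad \cJ(U):=\frac18\Big(\int|x|^2w\Big)\|\nabla|U|^2\|^2\,,\qquad
\fa:=\frac{2\cJ(Q)}{\cI(Q)}\,,
\]
and $\lambda_0:=(2\fa\eps^2)^{1/4}$. Let $\lambda(t)$ be determined by
\[
\ddot\lambda=2\lambda_0^4\lambda^{-5}\,,\qquad\dot\lambda^2=1-\lambda_0^4\lambda^{-4}\,,\qquad
\lambda(-\tau)=\tau\,,\qquad\dot\lambda(-\tau)<0\,.
\]
Then $\lambda=|t|+O(\lambda_0)$, and $\lambda$ attains its minimum $\lambda_0$ at a time $t_0=O(\lambda_0)$. We set
\[
ds=\frac{dt}{\lambda^2}\,,\quad\DD_s:=\lambda^2\DD\,,\quad b:=\lambda\dot\lambda\,,\quad
z:=\frac\eps\lambda\,,\quad\lambda_+(t):=\lambda(\max\{t,t_0\})\,.
\]
We have $\partial_s\lambda=b\lambda$, $\partial_sb=b^2+4\fa z^2$, and
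\begin{equation}\label{ints}
|b|\leq\lambda\,,\qquad z\leq C\lambda_0^2/\lambda\,,\qquad\int ds\leq C/\lambda_0\,,\qquad
\int\lambda\,ds\leq C\log N\,.
\end{equation}
The small parameters of the problem are
\[
\fe:=\lambda_0^2+\hbar\lambda_0^{-4}\,,\qquad\fe_0:=\lambda_0^2\,\fe\,.
\]
They satisfy $z^4+\hbar/z+\hbar\log N\leq C\fe_0$. Since $0<\beta<\frac25$, the ratio $\fe/\lambda_0$ is
bounded by a negative power of $N$.

Choose $\chi_*\in C_c^\infty$ with $\chi_*=|y|^2$ for $|y|\leq2$, and with Hessian
$-\kappa\leq D^2\chi_*\leq2+\kappa$. It is obtained by multiplying a convex function of linear growth with a slowly
varying cutoff. Let
\[
\ell:=100\log N\,,\quad\by_j:=\bx_j/\lambda\,,\quad\chi_j(y):=\ell^2\chi_*((y-\by_j)/\ell)\,,\quad
\chi:=\chi_1+\chi_2\,.
\]
Since $\lambda\ell\leq200/\kappa$, we may take $R$ so large that $\chi_j$ is supported in
$|\lambda y-\bx_j|<R/3$. From now on, we express all symbols in terms of
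\[
V(y):=\lambda\,e^{-ib\chi(y)/4}\,v(\lambda y)\,,\qquad\varrho:=|V|^2\,.
\]
This is a unitary change of variables, under which \eqref{hartree} becomes
\begin{equation}\label{frame}
\partial_sV=-i\big(-\Delta+\fa z^2\chi+b^2\Omega-w_z*\varrho\big)V
+b\big(Z\cdot\nabla+\tfrac12{\rm div}Z\big)V\,,
\end{equation}
where
\[
Z:=y-\tfrac12\nabla\chi\,,\qquad
\Omega:=\tfrac14\sum_j\big(\chi_j-(y-\by_j)\cdot\nabla\chi_j+\tfrac14|\nabla\chi_j|^2\big)\,.
\]
On the ball $|y-\by_j|\leq2\ell$, we have $\Omega=0$ and $Z=\by_j$.

Let $Q_j$ be $Q(\cdot-\by_j)$, multiplied by a smooth radial cutoff which equals $1$ for
$|y-\by_j|\leq\ell/2$ and $0$ for $|y-\by_j|\geq\ell$. Let $e_j:=Q_j/\|Q_j\|$, and let $P$ be the
{\em rank two} projection onto the span of $e_1,e_2$. We define
\[
G(V):=\|V\|_{H^1}^2+\fa z^2\int\chi\varrho-\frac12\int(w_z*\varrho)\varrho\,.
\]
Then $\lambda^{-2}G=E-\la v,kv\ra$, where $k$ generates the flow
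$\partial_sV=i(1-b^2\Omega)V+b(Z\cdot\nabla+\frac12{\rm div}Z)V$. This flow has the solutions $e^{is}e_j$.
Hence $i\dot P=[k,P]$, and Lemma \ref{lm-trunc} applies. Moreover,
\begin{equation}\label{Yj}
\DD_s\la e_j,V\ra=i\la e_j,V\ra-iY_j(V)\,,\quad
Y_j(V):=\la e_j,(1-\Delta+\fa z^2\chi-w_z*\varrho)V\ra\,.
\end{equation}

\step{(2) Reduction to finitely many modes}

Fix an integer $n_0\geq2/\kappa$. Let $\cX_0$ be the complex span of the functions
$y^\alpha\partial^{\alpha'}Q$ with $|\alpha|,|\alpha'|\leq n_0$. Given $\eta_0>0$, we choose a finite dimensional
space $\cX\supset\cX_0$, spanned by smooth real functions whose derivatives of every order are $O(e^{-|y|/2})$.
We require that every $h$ which is $H^1$-orthogonal to $\cX$ satisfies
\begin{equation}\label{orth}
\la f_1,h\ra=\la f_1f_2f_3,h\ra=0\quad(f_i\in\cX_0)\,,\qquad\|e^{-|y|/2}h\|\leq\eta_0\|h\|_{H^1}\,.
\end{equation}
For the first condition, we include $(1-\Delta)^{-1}f_1$ and $(1-\Delta)^{-1}(f_1f_2f_3)$ in $\cX$.
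The second one can be achieved by Rellich's theorem.

We place a copy of $\cX$ at each $\by_j$, and cut it off in the same way as $Q$. The cutoff changes the
relations that we use for these functions by $O(N^{-10})$. Such errors are absorbed in $\fe_0$ without further mention.
We decompose, orthogonally in $H^1$,
\[
V=U+h\,,\qquad U=U_1+U_2=U^0+U^1\,.
\]
Here $U_j$ is the component in the $j$-th copy of $\cX$, and $U^0$ is the component in the two copies of $\cX_0$.
These projections are uniformly bounded on $L^2$, and $U^1$ and $h$ depend only on $qV$. Outside the balls
$|y-\by_j|\leq\ell$, we have $V=h$.

The parameters are chosen in the order $\kappa,\eta,\cX,K,c_0,R$, where $\eta,K,c_0$ are introduced below.
Constants $C$ may depend on the parameters already chosen, but not on $R$.

For $U\in\cX$, let $d=d(U)$ be the $H^1$ distance from $U$ to the manifold
\[
\mathcal M:=\{e^{i\gamma}\mu^{-1}Q((\cdot-y_0)/\mu)\,:\,\gamma\in\R\,,\ |\mu-1|+|y_0|\leq\tfrac12\}\,.
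\]
Let $\bar d$ be the $H^1$ distance to the circle $\{e^{i\gamma}Q\}$. Furthermore, let
\[
\delta(U):=\|U\|^2-M\,,\qquad\cG(U):=\|U\|_{H^1}^2-\tfrac12\|U\|_{L^4}^4-M\,.
\]
In the next lemma, we consider one bubble and drop the index $j$.

\begin{lemma}\label{lm-cl}
Let $U\in\cX$, with $\|U\|\leq C$ and $\|qU\|\leq Cr$. Then, for $N$ large:
\begin{itemize}
\item[(a)] $|\delta|\leq Cd$ and $d\leq\bar d\leq C(|\delta|+\|qU\|)$. Moreover, $\|U^1\|_{H^1}\leq C_0d+\hbar$,
with $C_0$ independent of $\cX$.
\item[(b)] $c\,d^2-C|\delta|\bar d\leq\cG(U)\leq Cd^2+C|\delta|\bar d$, with an absolute constant $0<c<1$.
\item[(c)] There is $\sigma\in\R$ such that, up to errors $O(d+\bar d^2+z^2)$,
\[
\cI(U)=(1+2\sigma)\cI(Q)\,,\qquad\cJ(U)=(1-4\sigma)\cJ(Q)\,,\qquad Y(U)=2\sigma\la e,U\ra\,.
\]
\item[(d)] $\|\Im(\overline{\la e,U\ra}\,U)\|\leq Cd$ and
$|\Im(\overline{\la e,U\ra}\,Y(U))|\leq Cd\,(\bar d+z^2)$.
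\end{itemize}
\end{lemma}

\begin{proof}
All norms on $\cX$ are equivalent. The first bounds in (a) follow because $\mathcal M$ lies in the sphere of mass $M$,
and $|\la e,U\ra|^2=M+\delta-\|qU\|^2$. The parameters of a closest point of $\mathcal M$ satisfy
\[
|\mu-1|+|y_0|\leq C\min\{\bar d,\,d+\|qU\|\}\,,
\]
with an absolute constant. Its Taylor polynomial of order $n_0$ in $(\mu-1,y_0)$ belongs to $\cX_0$. This gives the last
bound in (a). The Taylor polynomial of first order differs from $U$ by $O(d+\bar d^2)$.
This gives (c) with $\sigma=\mu-1$, by scaling.

For (d), write $U=e^{i\gamma}(U_R+iU_I)$ with real $U_R,U_I$, where $\|U_I\|\leq d$ and $\|U_R-Q\|\leq C\bar d$.
Both expressions vanish if $U_I=0$. At $U=e^{i\gamma}Q$ and $z=0$, the derivative of the second one with respect to $U_I$
is a multiple of $(1-\Delta-Q^2)Q=0$.

For (b), we may assume that $\bar d$ is small. Otherwise $|\delta|$ is bounded below by (a), and the claim is trivial.
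Write $U=\widetilde Q+\xi$, where $\widetilde Q\in\mathcal M$ is closest in $L^2$. Then
$d\leq\|\xi\|_{H^1}\leq Cd$, and $\xi$ is orthogonal to the tangent space of $\mathcal M$.
We have $\cG(\widetilde Q)=0$ and $2\Re\la\widetilde Q,\xi\ra=\delta-\|\xi\|^2$. The term of $\cG(U)$
which is linear in $\xi$ equals $(1-\mu^{-2})(\delta-\|\xi\|^2)$. The remaining terms are
\[
\la\xi_1,L_+\xi_1\ra+\la\xi_2,L_-\xi_2\ra+O(\bar d\,\|\xi\|_{H^1}^2)\,,\qquad
\xi=e^{i\gamma}(\xi_1+i\xi_2)\,,
\]
where $L_+=1-\Delta-3Q^2$ and $L_-=1-\Delta-Q^2$. By \cite{kw,we}, $L_-$ is $H^1$-coercive on $\{Q\}^\perp$,
and $L_+$ is $H^1$-coercive on $\{Q,\,Q+y\cdot\nabla Q,\,\partial_1Q,\,\partial_2Q\}^\perp$.
These orthogonality conditions hold up to $O(|\delta|+\bar d\,\|\xi\|)$, and $\delta^2\leq C|\delta|\bar d$.
This proves (b).
\end{proof}

Let $\Phi=\1_r\Phi$ be any unit vector in $H^1$. Let $\mathbb X$ be the sum of the two copies of $\cX$, and
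$\mathbb Y:=\mathbb X+\Delta\mathbb X$. Then $U$ depends only on the $L^2$-projection of $V$ onto $\mathbb Y$.
Let $\nu$ be the Husimi measure of $\Phi$ on $\mathbb Y$. Its density is the normalized expectation, in coherent states,
of the restriction of $\Phi$ to the Fock space over $\mathbb Y$. We use two standard properties.
\begin{itemize}
\item The moments of $\nu$ are the anti-normally ordered expectations, see \cite{amni}. Hence
$\la\cR\ra=\int\cR\,d\nu+O(\hbar)$ for polynomials on $\mathbb Y$ with bounded degree and coefficients.
\item Let $\mathbb Y'\subset\mathbb Y$ be a subspace. Under $\nu$, the variable
$\hbar^{-1}\|P_{\mathbb Y'}V\|^2$ is a mixture of Gamma variables of mean and variance $n+\dim\mathbb Y'$.
Here $n$ is distributed as the number of particles in $\mathbb Y'$.
\end{itemize}
By the second property, the complement of $\{\|V\|^2\leq4g,\ \|qV\|\leq2r\}$ contributes $O(N^{-10})$ to every
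moment. We discard it, so that Lemma \ref{lm-cl} applies $\nu$-almost everywhere. We write
$d_j,\bar d_j,\delta_j$ for the quantities associated to $U_j$, and we set
\[
\sH:=\la\|h\|_{H^1}^2\ra\,,\qquad\cE:=\sH+\sum_j\int d_j^2\,d\nu\,.
\]

\begin{lemma}\label{lm-red}
Given $\eta>0$, the space $\cX$ can be chosen such that
\begin{equation}\label{red}
\Big|\la\cR(V)\ra-\int\cR(U)\,d\nu\Big|\leq\eta\,\cE+C\fe_0
\end{equation}
for the following symbols: $z^2\int\chi_j\varrho$, $z^2\int|\nabla\chi_j|^2\varrho$,
$\overline{\la e_i,V\ra}\,Y_j(V)$, and $\iint\sw(y,y')\varrho(y)\varrho(y')$. Here $\sw$ is one of the kernels
\[
w_z\,,\quad z\partial_zw_z\,,\quad(Z(y)-Z(y'))\cdot\nabla w_z\,,\quad
(\nabla\chi_j(y)-\nabla\chi_j(y'))\cdot\nabla w_z\,,
\]
with $w_z$ evaluated at $y-y'$.
\end{lemma}

\begin{proof}
It suffices to bound $\la\cR(V)-\cR(U)\ra$. The quadratic terms contribute
$O(z^2\sH^{1/2}+z^2\ell^2\sH)$, since $\la e_j,h\ra=\la e_j,(1-\Delta)h\ra=0$.
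In the quartic terms, we insert $V=U^0+U^1+h$. In the language of Lemma \ref{lm-app}, $U^0$ is a sum of modes
with envelope $\sum_je^{-|y-\by_j|/2}$, while $U^1$ and $h$ are fields. Every monomial to be estimated contains $h$.

Near each bubble, each kernel is the rescaling of a fixed radial function of $y-y'$. Thus, if $h$ is the only field, it is
paired with a multiple of $f_1f_2f_3$, up to $O(z^2)$ in $L^2$. By \eqref{orth}, these monomials contribute
$O(z^2\sH^{1/2})$. By Lemma \ref{lm-cl} (a), $\la\|U^1\|_{H^1}^2\ra\leq2C_0^2\cE+C\hbar$.
Lemma \ref{lm-app} and \eqref{orth} now bound the monomials with two fields by
\[
C_0'\,(\cE+C\hbar)^{1/2}(\eta_0^2\sH+C\hbar\log N)^{1/2}\,,
\]
with $C_0'$ independent of $\cX$. Those with more fields are bounded by $Cr\log N\,(\cE+\hbar)$.
It remains to take $\eta_0$ small.
\end{proof}

\step{(3) The Lyapunov operator}

Let $\zeta(x)$ be smooth, with $|\zeta|\leq1$ and $|\nabla\zeta|\leq C/R$. We require that $\zeta=1$ for
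$|x-\bx_1|\leq R/3$ and $\zeta=-1$ for $|x-\bx_2|\leq R/3$. The mass imbalance
$\widehat\delta:=\hbar\sum_i\zeta(x_i)$ commutes with $\cN$. We define
\begin{equation}
F:=\widehat G-G_*+K\big(\lambda_0^2\cN+\ff(\widehat\delta)+\fe_0\big)+c_0\lambda^2\cN\,,
\end{equation}
where $G_*:=2M+2z^2(\fa\cI(Q)+\cJ(Q))$, and
\[
\ff(x):=(x^2+\lambda_0^4)^{1/2}-\lambda_0^2\;\simeq\;\min\{\lambda_0^{-2}x^2,|x|\}\,.
\]

\begin{proposition}\label{prp-coer}
Let $\eta$ be small, $K$ large, and $0<c_0\leq1$. Every unit vector $\Phi=\1_r\Phi$ satisfies
\begin{gather}
\la F\ra\geq(1-\kappa)\sH+\frac c2\sum_j\int d_j^2\,d\nu+c_0\lambda^2\la\cN\ra
+\frac K2\la\lambda_0^2\cN+\ff(\widehat\delta)+\fe_0\ra\,,\label{coer}\\
\sum_j\int\big(|\delta_j|\bar d_j+(\lambda_0^2+c_0\lambda^2)\bar d_j^2\big)\,d\nu\leq C\la F\ra\,,\label{soft}\\
\la F\ra\leq C\la\|qV\|_{H^1}^2\ra+C\lambda_0^{-2}\|\widehat\delta\,\Phi\|^2+C\fe_0\,.\label{upper}
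\end{gather}
\end{proposition}

\begin{proof}
We first compare $\delta_j$ with $\widehat\delta$. Let $\fg(x):=x^2+\min\{\lambda_0^{-2}x^2,r|x|\}$. Then
$\fg(x+x')\leq4\fg(x)+4\fg(x')$, and $\fg\leq C\ff$ on bounded sets. Let $n_j(V)$ be the squared norm of the
$L^2$-projection of $V$ onto the $j$-th copy of $\cX_0$. We use three facts.
\begin{itemize}
\item By \eqref{orth}, $|\delta_j-(n_j-M)|\leq\|U^1\|^2\leq Cr^2$.
\item By the Gamma law, $\int\fg(n_j-M)\,d\nu\leq4\la\fg(\widehat n_j-M)\ra+C\hbar\lambda_0^{-2}$.
\item The operator $M\pm\frac12\widehat\delta-\widehat n_j$, with the sign $+$ for $j=1$, commutes with $\widehat\delta$
and $\cN$. It lies between $0$ and $\cN\leq r^2$, and its expectation is at most $\la\|U^1+h\|^2\ra$.
\end{itemize}
Since $\fg(x)\leq Cr|x|$ for $|x|\leq Cr^2$, they imply that
$\int\fg(\delta_j)\,d\nu\leq C(\la\ff(\widehat\delta)\ra+r\cE+\fe_0)$.
By Lemma \ref{lm-cl} (a), $|\delta_j|\bar d_j+\lambda_0^2\bar d_j^2\leq C\fg(\delta_j)+C\lambda_0^2\|qU\|^2$. Therefore,
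\begin{equation}\label{star}
\sum_j\int\big(|\delta_j|\bar d_j+\lambda_0^2\bar d_j^2\big)\,d\nu
\leq C\la\lambda_0^2\cN+\ff(\widehat\delta)+\fe_0\ra+Cr\,\cE\,.
\end{equation}
Lemma \ref{lm-cl} (a) also gives
\begin{equation}\label{dbar}
\int\bar d_j^2\,d\nu\leq C\int\delta_j^2\,d\nu+C\la\cN+\hbar\ra\leq C\la\cN+\hbar\ra+C\cE\,.
\end{equation}

Next, Taylor expansion of $w_z$ yields
$G(U_j)=M+\cG(U_j)+z^2(\fa\cI+\cJ)(U_j)+O(z^4)$. By the choice of $\fa$, the terms linear in $\sigma$ in
Lemma \ref{lm-cl} (c) cancel, so that
\begin{equation}\label{stat}
(\fa\cI+\cJ)(U_j)=(\fa\cI+\cJ)(Q)+O(d_j+\bar d_j^2+z^2)\,.
\end{equation}
Using $\|V\|_{H^1}^2=\|U\|_{H^1}^2+\|h\|_{H^1}^2$ and Lemma \ref{lm-red}, we arrive at
\[
\Big|\la G\ra-G_*-\sH-\sum_j\int\cG(U_j)\,d\nu\Big|
\leq(2+2\fa)\eta\,\cE+C\lambda_0^2\sum_j\int\bar d_j^2\,d\nu+C\fe_0\,.
\]
For $\eta\ll c\kappa$ and $K$ large, Lemma \ref{lm-cl} (b) and \eqref{star} give \eqref{coer}.
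Then \eqref{soft} follows from \eqref{star} and \eqref{dbar}. The same estimates give \eqref{upper},
because $\sH\leq\la\|qV\|_{H^1}^2\ra$ and $d_j\leq\bar d_j$.
\end{proof}

\step{(4) Propagation of the energy bound}

\begin{proposition}\label{prp-coll}
Let $\Phi_1\in H^2$ with $\|\Phi_1\|\leq1$, and assume that, at $t=-\tau$,
\begin{equation}\label{entry}
\la\|qV\|_{H^1}^2\ra+\|\widehat\delta\,\Phi_1\|^2\preceq\hbar+\eps^4\,.
\end{equation}
Let $\Phi$ be the truncated solution with $\Phi(-\tau)=\1_r\Phi_1$. Then, for $|t|\leq\tau$,
\begin{equation}\label{coll}
\la F\ra\preceq\lambda_+^2\,\fe\,,\qquad
\|\Phi-\Xi\|+\int_{-\tau}^\tau\|(\partial_t+iH_N)\Xi\|\,dt\preceq\fe^{1/2}\,.
\end{equation}
\end{proposition}

\begin{proof}
In the differential inequalities, we normalize $\Phi$. From \eqref{frame}, we compute
\begin{align*}
\DD_sG={}&2b\int\nabla\overline V\cdot(\nabla Z)\nabla V-\frac b2\int(\Delta\,{\rm div}Z)\varrho
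-2b^2\int\nabla\Omega\cdot\Im(\overline V\nabla V)\\
&+\fa bz^2\sum_j\int(\by_j-Z)\cdot\nabla\chi_j\,\varrho-2\fa bz^2\int\chi\varrho\\
&+\frac b2\iint\big(z\partial_zw_z+(Z(y)-Z(y'))\cdot\nabla w_z\big)\varrho(y)\varrho(y')\,.
\end{align*}
In the first four terms, we may replace $V$ by $h$. Since $-\kappa\leq2\nabla Z\leq2+\kappa$, their
expectation is at most
\[
\big(2b_++\kappa\lambda+C\lambda\ell^{-2}+C\lambda^2\ell+C\lambda z^2\ell^2\big)\sH\,,\qquad b_+:=\max\{b,0\}\,.
\]
To the last two terms, we apply Lemma \ref{lm-red}. Their value at $U$ is
$-2bz^2\sum_j(\fa\cI+\cJ)(U_j)+O(bz^4)$. We use \eqref{stat}, \eqref{soft} and $|b|z^2\leq C\lambda_0^3$.
For $\eta$ small, it follows that their expectation differs from $\partial_sG_*$ by at most
$(\kappa\lambda+C\lambda_0)\la F\ra+C\lambda\fe_0$.

By \eqref{Yj}, the symbol of $\DD_s\cN$ is $-2\sum_j\Im(\overline{\la e_j,V\ra}\,Y_j)$.
Lemma \ref{lm-red}, Lemma \ref{lm-cl} (d) and \eqref{dbar} give
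\[
|\la\DD_s\cN\ra|\leq C\big(\cE+\fe_0+\cE^{1/2}\la\cN\ra^{1/2}\big)\,.
\]
With $\omega^2:=K\lambda_0^2+c_0\lambda^2$, we obtain
$\la\DD_s(\omega^2\cN)\ra\leq2b_+c_0\lambda^2\la\cN\ra+C\omega\la F\ra$. Here $C$ is independent of $c_0$,
and we fix $c_0$ such that $C\sqrt{c_0}\leq\kappa$.

The multiplication operator $\ff(\widehat\delta)$ commutes with the interaction. Hence
\[
\la\DD\ff(\widehat\delta)\ra=2\hbar\sum_i\Im\la\Phi,\ff'(\widehat\delta)\,\nabla\zeta(x_i)\cdot\nabla_{x_i}\Phi\ra\,.
\]
On the support of $\nabla\zeta$, we have $\chi=0$ and $V=h$. Since $|\ff'|\leq1$, we obtain
\begin{equation}\label{flux}
|\la\DD_s\ff(\widehat\delta)\ra|+|\la\DD_s\widehat\delta\ra|\leq C\lambda R^{-1}\sH\,.
\end{equation}
We take $R\gg K/\kappa$. Adding these estimates, and using \eqref{coer} and Lemma \ref{lm-trunc} (a), we find
\[
\frac d{ds}\la F\ra\leq\big(2b_++10\kappa\lambda+C\lambda_0+C\lambda^2\ell\big)\la F\ra+C\lambda\fe_0\,.
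\]
Now $\exp(\int2b_+\,ds)=\lambda_+^2/\lambda_0^2$, and $\int(\lambda_0+\lambda^2\ell)\,ds\leq C$. Initially,
$\la F\ra\preceq\fe_0$ by \eqref{upper}, because the operators in \eqref{entry} commute with $\1_r$.
Together with \eqref{ints}, this proves the first bound in \eqref{coll}.

It remains to bound $(\DD_s\cN)\Phi$ in norm. Let $J(f):=\Im(\overline{\la e_j,V\ra}\la f,V\ra)$. Then
\[
\Im(\overline{\la e_j,V\ra}\,Y_j)=J\big((1-\Delta+\fa z^2\chi)e_j\big)
-\int\varrho(y)\,J\big(w_z(\cdot-y)e_j\big)\,dy\,.
\]
In each $J(f)$, we split $\la f,V\ra=\la f,h\ra+\la f,U\ra$. The terms with $h$ are estimated as in
Lemma \ref{lm-app} (c). In the terms with $U$, we expand $U_j$ in a real basis. They become a finite sum of
products $m(V)J'(V)$. Here $m$ is a constant or a bounded quadratic form, and $J'$ is a coordinate of
$\Im(\overline{\la e_j,U\ra}\,U_j)$. We have $\widehat{mJ'}=\widehat m\widehat{J'}+O(\hbar)$. Moreover,
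$\|\widehat{J'}\Phi\|^2=\int J'^2\,d\nu+O(\hbar)\leq C(\cE+\hbar)$, by Lemma \ref{lm-cl} (d). Therefore,
\[
\|\DD_s\cN\|\leq C/z\,,\qquad\|(\DD_s\cN)\Phi\|^2\preceq\la F\ra+\hbar z^{-2}\preceq\lambda^2\fe\,.
\]
Since also $\la\cN\ra\preceq\fe$, the second bound in \eqref{coll} follows from Lemma \ref{lm-trunc} (b) and \eqref{ints}.
\end{proof}

\section{The law of the relative phase}\label{sec-phase}

We introduce the quadratic symbols
\[
I:=\int(\chi_1-\chi_2)\varrho\,,\quad A:=\int\nabla(\chi_1-\chi_2)\cdot\Im(\overline V\nabla V)\,,\quad
B:=\overline{\la e_1,V\ra}\la e_2,V\ra\,.
\]
The argument of $B$ is the relative phase of the two bubbles.

\begin{lemma}\label{lm-mod}
Define operators $R_1,\dots,R_4$ by
\begin{align*}
\DD_s\widehat I&=2\widehat A+R_1\,,&
\DD_s\widehat A&=-4\widehat\delta-12\fa z^2\widehat I+R_2\,,\\
\DD_s\widehat\delta&=R_3\,,&
\DD_s\widehat B&=i\,\cI(Q)^{-1}\widehat I\widehat B+R_4\,.
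\end{align*}
Then every unit vector $\Phi=\1_r\Phi$ satisfies
\begin{equation}\label{mod}
|\la R_1\ra|+|\la R_2\ra|+\lambda^{-1}|\la R_3\ra|\preceq\la F\ra\,,\qquad
|\la R_4\ra|\preceq\lambda_0\lambda+\frac{\la F\ra}{\lambda_0\lambda}\,.
\end{equation}
\end{lemma}

\begin{proof}
The bound on $R_3$ is \eqref{flux}. Let $I_j$ and $A_j$ be defined as $I$ and $A$, with $\chi_j$ in place of
$\chi_1-\chi_2$. By \eqref{frame}, $\DD_sI_j=2A_j+\dots$, and
\begin{align*}
\DD_sA_j={}&2\int\nabla\overline V\cdot D^2\chi_j\nabla V-\fa z^2\int|\nabla\chi_j|^2\varrho\\
&+\frac12\iint(\nabla\chi_j(y)-\nabla\chi_j(y'))\cdot\nabla w_z\,\varrho(y)\varrho(y')+\dots
\end{align*}
The dots stand for quadratic terms of order at most one, whose coefficients are $O(\ell^2)$ and vanish on the support
of $U$. Their expectations are $\preceq\sH$. This settles $R_1$.

In the symbol of $R_2$, we may replace $V$ by $U$ and integrate against $\nu$, with an error $\preceq\cE+\fe_0$.
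For the kinetic term and for $\widehat\delta$, this follows from
$\la\nabla U_j,\nabla h\ra=-\la U_j,h\ra$ and \eqref{orth}, by which only the component $U^1$ contributes.
For the other terms, it is Lemma \ref{lm-red}. Since $y\cdot\nabla w_z=-2w_z-z\partial_zw_z$, we find
\[
(\DD_sA_j)(U)=4\cG(U_j)-4\delta_j+8z^2\cJ(U_j)-4\fa z^2\cI(U_j)+O(z^4)\,.
\]
By Lemma \ref{lm-cl} (b), (c), this equals $-4\delta_j-12\fa z^2(\cI(U_j)-\cI(Q))$, up to
$O(d_j^2+|\delta_j|\bar d_j+z^2\bar d_j^2+z^4)$. We take the difference over $j$, and use \eqref{soft}.

Finally, \eqref{Yj} gives $\DD_sB=i\,\overline{Y_1}\la e_2,V\ra-i\,\overline{\la e_1,V\ra}\,Y_2$.
By Lemma \ref{lm-cl} (c), its value at $U$ is $i\,\cI(Q)^{-1}I(U)B(U)+\sum_jO(d_j+\bar d_j^2+z^2)$.
The difference between $\la\widehat I\widehat B\ra$ and $\int I(U)B(U)\,d\nu$ is $O(\ell^2\sH^{1/2}+\ell^2\hbar)$.
Thus Lemma \ref{lm-red} and \eqref{soft} give $|\la R_4\ra|\preceq\la F\ra^{1/2}+\lambda^{-2}\la F\ra$,
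which implies the claim.
\end{proof}

We now solve the adjoint of this linear system. Let $p_1,p_2,p_3$ vanish at $t=\tau$, and let
\[
\partial_sp_1=12\fa z^2p_2-\cI(Q)^{-1}\,,\qquad\partial_sp_2=-2p_1\,,\qquad\partial_sp_3=4p_2\,.
\]

\begin{lemma}\label{lm-ode}
We have $|p_i|\leq C\lambda_+^{-i}$. Moreover, $\lambda_0^3\,p_3(-\tau)$ has a nonzero limit as $N\to\infty$.
\end{lemma}

\begin{proof}
We use the variable $\varsigma:=\lambda_0(s(\tau)-s)$, which satisfies $0\leq\varsigma\leq C\lambda_0/\lambda_+$.
The functions $\mathsf x:=\lambda_0/\lambda$ and $\mathsf p:=\frac12\cI(Q)\lambda_0^2p_2$ solve
\[
\mathsf x''=-2\mathsf x^3\,,\quad\mathsf x'^2=1-\mathsf x^4\,,\qquad
\mathsf p''+12\mathsf x^2\mathsf p=1\,,\quad\mathsf p(0)=\mathsf p'(0)=0\,.
\]
Hence $|\mathsf p|\leq C\varsigma^2$ and $|\mathsf p'|\leq C\varsigma$, which gives the bounds.
As $N\to\infty$, $\mathsf x$ converges to the solution with $\mathsf x(0)=0$ and $\mathsf x'(0)=1$. The range of
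$\varsigma$ converges to $[0,\varpi]$, where $\varpi$ is the first positive zero of this solution.
In the limit, $\xi:=\mathsf x^2$ solves $\xi''=2-6\xi^2$, and one checks that
$\mathsf p=\frac18(2\xi+\varsigma\xi')$. Consequently,
\[
\lambda_0^3\,p_3(-\tau)\longrightarrow-\frac8{\cI(Q)}\int_0^\varpi\mathsf p\,d\varsigma
=-\frac1{\cI(Q)}\int_0^\varpi\mathsf x^2\,d\varsigma\neq0\,.\qedhere
\]
\end{proof}

Let $\widehat X:=p_1\widehat I+p_2\widehat A+p_3\widehat\delta$. It is the quantization of a self-adjoint
first order operator $X$, so that $e^{i\mu\widehat X}=(e^{i\mu\hbar X})^{\otimes N}$. We have $\widehat X(\tau)=0$, and
\begin{equation}\label{DX}
\DD_s\widehat X=-\cI(Q)^{-1}\widehat I+p_1R_1+p_2R_2+p_3R_3\,.
\end{equation}

\begin{proposition}\label{prp-phase}
In the situation of Proposition \ref{prp-coll}, we have, for every fixed integer $m\geq1$,
\[
\la\Phi(\tau),\widehat B^m\Phi(\tau)\ra
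-\la\Phi_1,\widehat B^me^{im\widehat X}\Phi_1\ra\big|_{t=-\tau}\longrightarrow0\,.
\]
\end{proposition}

\begin{proof}
\step{(1) Extension of the bounds to all vectors.}
Let $F^\sharp:=F+N^{C_1}(1-\1_r)$. Each of the operators $F,R_1,\dots,R_4$ is the sum of a kinetic term,
which commutes with $\cN$, and of an operator of norm at most $N^C$. The kinetic terms are dominated, in the sense
of $\preceq$, by the quantization of $\|V\|_{H^1}^2$. The latter is at most $F+N^C$. Moreover, $F\geq2\fe_0$ on
the range of $\1_r$. For $C_1$ large, the Cauchy-Schwarz inequality therefore shows that
\[
F^\sharp\geq\fe_0\,,\qquad\la\|V\|_{H^1}^2\ra\leq C\la1+F^\sharp\ra\,,
\]
and that \eqref{mod} holds for {\em all} unit vectors, with $F^\sharp$ in place of $F$.
By polarization, these bounds extend to matrix elements between different vectors.

\step{(2) Admissible vectors.}
We call a vector admissible if its norm is bounded and $\la F^\sharp\ra\preceq\lambda_+^2\fe$.
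Thus $\Phi$ is admissible. Let $Y$ be $\vartheta(\cN/r^2)$, or a fixed power of $\widehat B$ or $\widehat B^*$.
Then $Y$ commutes with $\cN$. By Lemma \ref{lm-app} (c), $\|[F,Y]\|\preceq\hbar/z\preceq\fe_0$. Here we also use
that $\widehat B$ shifts $\widehat\delta$ by $2\hbar$. Hence $\|F^\sharp Y(F^\sharp)^{-1}\|\preceq1$.
By interpolation, $Y$ preserves admissibility.

Next, let $\Xi'$ be admissible and supported in $\cN\leq r^2/2$. We claim that $e^{i\mu\widehat X}\Xi'$ is admissible for
$|\mu|\leq m$. Since $\zeta$ commutes with $q$, we have $\|[X,q]\|\leq C\lambda_0^{-2}$. Therefore,
\[
\|(1-\1_r)e^{i\mu\widehat X}\Xi'\|\leq Ce^{-r^2/(2\hbar)}\|e^qe^{i\mu\hbar X}e^{-q}\|^N
\leq Ce^{-r^2/(2\hbar)+C\lambda_0^{-2}}\,.
\]
Thus the difference between $F$ and $F^\sharp$ is negligible in these vectors.
The commutators of $F$ with $\widehat I$ and $\widehat A$ are $\hbar$ times quantized symbols of the type appearing in
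$\DD_sI$ and $\DD_sA$, plus bounded terms. By \eqref{sob}, their expectations are $\preceq\hbar\la1+F^\sharp\ra$.
Moreover, $i[F,\widehat\delta]=\hbar R_3$. It follows that
\[
\Big|\frac d{d\mu}\la F\ra\Big|\preceq\hbar\lambda_0^{-2}+\hbar\lambda_0^{-3}\la F^\sharp\ra\,.
\]
Here $\hbar\lambda_0^{-2}\leq\fe_0$, and $\hbar\lambda_0^{-3}\leq N^{-1/3}$. This proves the claim.

\step{(3) Almost conservation.}
Let $O:=\widehat B^me^{im\widehat X}$. Then
\[
\DD_sO=\sum_{j=0}^{m-1}\widehat B^j(\DD_s\widehat B)\widehat B^{m-1-j}e^{im\widehat X}
+i\widehat B^m\int_0^me^{i\mu\widehat X}(\DD_s\widehat X)e^{i(m-\mu)\widehat X}\,d\mu\,.
\]
We insert Lemma \ref{lm-mod} and \eqref{DX}. The terms containing $\widehat I$ cancel, up to commutators bounded by
\[
\|[\widehat I,\widehat B]\|+\|[\widehat I,\widehat X]\|\preceq\hbar\lambda_0^{-2}\leq\fe\,.
\]
In $\la\Xi,(\DD_sO)\Xi\ra$, each remainder $R_i$ stands between two admissible vectors. By \eqref{mod} and
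Lemma \ref{lm-ode},
\[
|\la\Xi,(\DD_sO)\Xi\ra|\preceq\fe+\lambda_0\lambda
+\Big(\frac1{\lambda_0\lambda}+\frac1{\lambda_+^2}+\frac\lambda{\lambda_+^3}\Big)\lambda_+^2\,\fe
\preceq\frac{\lambda\,\fe}{\lambda_0}\,.
\]
We integrate, using \eqref{ints}, \eqref{coll}, and the boundedness of $O$. The total change of $\la\Xi,O\Xi\ra$ is
$\preceq\fe/\lambda_0+\fe^{1/2}$, which tends to zero. Since $\|\Xi(-\tau)-\Phi_1\|$ and $\|\Xi(\tau)-\Phi(\tau)\|$
tend to zero, the proof is complete.
\end{proof}

\section{Proof of the main theorem}\label{sec-proof}

\step{(1) The times before the collapse}

We apply Proposition \ref{prp-reg} on $[-1,-\tau]$, with $\theta=0$. By \eqref{data}, we may take $\mathsf k=C\hbar$.
Part (i) of Theorem \ref{thm-main} then follows from \eqref{conc} and \eqref{hartree-nls}.
At $t=-\tau$, we obtain a vector $\Phi_1$ with
\begin{equation}\label{phi1}
\|\Psi_N(-\tau)-\Phi_1\|\to0\,,\qquad\la\Phi_1,\cK_0(-\tau)\Phi_1\ra\preceq\hbar\,.
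\end{equation}
Let $u:=u_0^\eps(-\tau)$, written in the moving frame. The right hand side of \eqref{merle} equals $N^{-\kappa R/2}$.
Hence, for $R$ large, \eqref{hartree-nls} and the initial conditions for $\lambda$ give
\begin{equation}\label{match}
\|u-e^{i/\tau}(Q_1+Q_2)\|_{H^1}\preceq\eps^2\,.
\end{equation}
Since $|b\nabla\chi|\leq C$, the norms $\|v\|_{1,\tau}$ and $\|V\|_{H^1}$ are comparable at $t=\pm\tau$.
Thus \eqref{phi1}, \eqref{match} and \eqref{con c} imply \eqref{entry}. Let $\Phi$ be the truncated solution of
Proposition \ref{prp-coll}.

\step{(2) The moments of $\widehat B$}

We claim that, for every $m\geq1$,
\begin{equation}\label{moments}
M^{-m}\la\Phi(\tau),\widehat B^m\Phi(\tau)\ra\longrightarrow
\begin{cases}1&\text{if }\beta<\frac13\,,\\0&\text{if }\beta>\frac13\,.\end{cases}
\end{equation}
By Proposition \ref{prp-phase} and \eqref{conc}, it suffices to find the limit of
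$\la\Phi_1,e^{im\widehat X}\Phi_1\ra$ at $t=-\tau$.

Let $\beta<\frac13$. The norm of $X:H^1\to L^2$ is $\preceq\lambda_0^{-3}$, and its symbol vanishes at $Q_1+Q_2$.
Let $q_u$ project onto $\{u\}^\perp$. We bound the quantization of $q_uXq_u$ by means of \eqref{phi1}, and we apply
\eqref{conc} to the bounded operator $X-q_uXq_u$. For $\kappa$ small, this gives
\[
\|\widehat X\Phi_1\|\preceq\lambda_0^{-3}(\hbar^{1/2}+\eps^2)\,,\qquad\text{and hence}\qquad\|\widehat X\Phi_1\|\to0\,.
\]

Let $\beta>\frac13$. By \eqref{phi1}, the vector $\Phi_1':=e^{im\widehat X}\Phi_1$ satisfies $\la\cN\ra\preceq\hbar$
with respect to
\[
u':=e^{im\hbar X}u\,,\qquad\text{where}\qquad\|u'-e^{im\hbar p_3\zeta}u\|\preceq\hbar\lambda_0^{-2}\,.
\]
We have $B(e^{i\alpha\zeta}u)=e^{-2i\alpha}B(u)$ and $\hbar p_3\to0$. Hence Lemma \ref{lm-ode} gives
$|B(u')-B(u)|\geq c'\hbar\lambda_0^{-3}$, with $c'>0$. On the other hand,
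\[
(B(u')-B(u))\la\Phi_1,\Phi_1'\ra
=\la(\widehat B-B(u))^*\Phi_1,\Phi_1'\ra-\la\Phi_1,(\widehat B-B(u'))\Phi_1'\ra\,.
\]
By \eqref{conc}, it follows that
$|\la\Phi_1,\Phi_1'\ra|\preceq\lambda_0^3\hbar^{-1/2}\leq CN^{(1-3\beta)/2}$.
This proves \eqref{moments}, for $\kappa$ small.

\step{(3) Decomposition according to the phase}

We now write $\Phi$ for $\Phi(\tau)$. Let $|k_1,k_2\ra$ denote the occupation number states of the modes $e_1,e_2$.
Following \cite{peba}, we define a unitary operator $\sT$, acting only on these modes, by
\[
\sT|k_1,k_2\ra:=|k_1+1,k_2-1\ra\quad(k_2\geq1)\,,\qquad\sT|k,0\ra:=|0,k\ra\,.
\]
Then $\widehat B=\sT\mathsf b$, where $\mathsf b:=\hbar\sqrt{(k_1+1)k_2}$, and
$\|[\mathsf b,\sT]\|\leq C\hbar^{1/2}$. From \eqref{coll}, \eqref{coer} and \eqref{soft}, we obtain
\[
\la\|qV\|_{H^1}^2\ra\preceq\fe\,,\qquad
\|(\mathsf b-M)\Phi\|^2\leq C\sum_j\int\bar d_j^2\,d\nu+C\hbar\preceq\fe\,.
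\]
Thus \eqref{moments} also holds for $\la\Phi,\sT^m\Phi\ra$. The spectral measure of $\arg\sT$ in $\Phi$ therefore
converges weakly to a probability measure $\mathsf m$. This is the point mass at $0$ if $\beta<\frac13$, and the
uniform measure if $\beta>\frac13$.

Let $n:=\lceil\fe^{-1/8}\rceil$ and $\theta_l:=2\pi l/n$. Choose a smooth partition of unity
$\psi_1,\dots,\psi_n$ on the circle, with $\psi_l$ supported within a distance $2\pi/n$ from $\theta_l$,
and with Fourier coefficients satisfying $\sum_k|k||\widehat\psi_l(k)|\leq Cn$.
Let $\Phi^{(l)}:=\psi_l(\arg\sT)\Phi$. Then
\[
\sum_l\|\Phi^{(l)}\|^2\leq1\,,\qquad\|(\mathsf b-M)\Phi^{(l)}\|\preceq n\,\fe^{1/2}\,.
\]
Since $\lambda(\tau)=\tau+O(\lambda_0)$, the $H^1$ distance in the moving frame between $u_\theta(\tau)$ and
$e^{-i/\tau}(Q_1+e^{i\theta}Q_2)$ is $\preceq\lambda_0$. The mass in the mode $e_1-e^{i\theta}e_2$ is at most
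$M-\Re(e^{-i\theta}\widehat B)$. Hence, in any vector,
\[
\la\cK_\theta(\tau)\ra\preceq\la\|qV\|_{H^1}^2\ra+\la M-\Re(e^{-i\theta}\widehat B)+\lambda_0^2\ra\,.
\]
The first operator on the right commutes with $\sT$. It follows that
\begin{equation}\label{cells}
\la\Phi^{(l)},\cK_{\theta_l}(\tau)\Phi^{(l)}\ra\preceq n^{-2}\|\Phi^{(l)}\|^2+n\,\fe^{1/2}\,.
\end{equation}

\step{(4) The times after the collapse}

Fix $t\in(0,1]$, and let $\mathcal U:=e^{-i(t-\tau)H_N}$, so that $\|\Psi_N(t)-\mathcal U\Phi\|\to0$.
Let $\cR(v)=\la v^{\otimes k},Ov^{\otimes k}\ra$, with $O$ bounded. We apply Proposition \ref{prp-reg} and \eqref{conc}
to each $\Phi^{(l)}$. By \eqref{cells}, and since $\hbar\eps^{-2}\leq C\fe$,
\[
\sum_l\big\|\big(\widehat\cR-\cR(u^\eps_{\theta_l}(t))\big)\mathcal U\Phi^{(l)}\big\|
\preceq n^{-1/2}+n^{3/2}\fe^{1/4}\leq C\fe^{1/16}\,.
\]
For $\kappa$ small, this shows that $\widehat\cR\,\mathcal U\Phi-\mathcal Uf_N(\arg\sT)\Phi\to0$, where
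\[
f_N(\theta):=\sum_l\cR(u^\eps_{\theta_l}(t))\,\psi_l(\theta)\,.
\]
By \eqref{hartree-nls}, $f_N(\theta)$ converges uniformly to $\cR(u_\theta(t))$. We conclude that
\[
\tr\big(O\gamma_N^{(k)}(t)\big)\longrightarrow
\int\la\phi_\theta(t)^{\otimes k},O\,\phi_\theta(t)^{\otimes k}\ra\,d\mathsf m(\theta)\,.
\]
Weak convergence of density matrices to a limit of trace one implies convergence in trace norm.
This proves (ii) and (iii). \qed

\appendix

\section{Bounds on the interaction, and the two-point blowup solutions}

Let $\eps\leq z\leq1$, and let $|\sw(y,y')|\leq Cz^{-2}\1(|y-y'|\leq Cz)$. We consider monomials
\[
\cR(V)=\iint\sw(y,y')\,\overline{V_1(y)V_2(y')}\,V_3(y)V_4(y')\,dy\,dy'\,.
\]
A factor $V_i$ is called a {\em mode} if $V_i=\la e,V\ra f$, with $\|e\|,\|f\|,\|f\|_{L^\infty}\leq C$.
It is called a {\em field} if $V_i=LV$, where $L=Lq$ is bounded on $L^2$ and on $H^1$.
An {\em envelope} is a bounded function $\mathsf e$ such that $|f(y')|\leq C\mathsf e(y)$ for $|y-y'|\leq Cz$
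and all modes. We write $\cK_L:=\la\|LV\|_{H^1}^2\ra$. Part (a) of the next lemma is a variant of the
pairing estimate of \cite{nanaso}.

\begin{lemma}\label{lm-app}
Let $\Phi=\1_r\Phi$ be a unit vector.
\begin{itemize}
\item[(a)] If $\cR$ has two modes and two fields $LV,L'V$, then
\[
|\la\cR\ra|\leq C\,\cK_L^{1/2}\big(\la\|\mathsf eL'V\|^2\ra+\|L'\|^2\hbar\log N\big)^{1/2}\,,
\]
with $C$ independent of $L$ and $L'$.
\item[(b)] If $\cR$ has one mode and three fields, or four fields, then
$|\la\cR\ra|\leq Cr\log N\sum_i\cK_{L_i}$.
\item[(c)] Let $V_1$ be a mode, $V_2=V_4=V$, and $V_3=LV$ with any bounded $L$. Then $\|\widehat\cR\|\leq C/z$, and
\[
\|\widehat\cR\Phi\|^2+\|\widehat\cR^*\Phi\|^2\leq C\big(\cK_L\log N+\hbar z^{-2}\big)\,.
\]
\end{itemize}
\end{lemma}

\begin{proof}
We apply H\"older's inequality and $\|f\|_{L^p}^2\leq Cp\|f\|_{H^1}^2$, with $p=\log N$. This gives
\begin{equation}\label{sob}
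\int|\sw(y,y')|\,|f(y)|^2\,dy\leq C\log N\,\|f\|_{H^1}^2\,.
\end{equation}
In particular, $\|\sw(\cdot,y')f\|_{H^{-1}}^2\leq C\log N\,\|f\|_{L^\infty}^2$.
Let $a_i(y)$ be the annihilation operator corresponding to $V_i(y)$. Then
\[
\la\cR\ra=\iint\sw(y,y')\,\la a_1(y)a_2(y')\Phi,\,a_3(y)a_4(y')\Phi\ra\,.
\]
For a mode and a field $LV$, we have $\iint|\sw|\,\|a_i(y)a_j(y')\Phi\|^2\leq C\la\|\mathsf eLV\|^2\ra$.
For two fields, the same integral is at most $Cr^2\log N\,\cK_L$, by \eqref{sob} and $\cN\leq r^2$.
By the Cauchy-Schwarz inequality, this proves (b). It also proves (a) if the fields are on opposite sides.

Otherwise, we may assume that $V_3=LV$ and $V_4=L'V$. Then
\[
\la\cR\ra=\int\la\mathsf c(y)^*\Phi',a_3(y)\Phi\ra\,dy\,,\qquad
\mathsf c(y):=\int\sw(y,y')\,\overline{f_1(y)f_2(y')}\,a_4(y')\,dy'\,,
\]
where $\Phi'$ is obtained from $\Phi$ by applying the two mode annihilators.
We pair $H^{-1}_y$ with $H^1_y$, and normal order $\|\mathsf c(\cdot)^*\Phi'\|_{H^{-1}_y}^2$.
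By the Schur test, the normal ordered term is at most $C\la\|\mathsf eL'V\|^2\ra$.
By \eqref{sob}, the commutator term is at most $C\|L'\|^2\hbar\log N$.

In (c), we have $\widehat\cR=\int a_{y'}^*\,a^*(e)\,a(L^*f_{y'})\,a_{y'}\,dy'$, where
$\|f_{y'}\|\leq C/z$ and $\|f_{y'}\|_{H^{-1}}^2\leq C\log N$. We test against a unit vector, and apply the
Cauchy-Schwarz inequality in $y'$. The claims follow from $\int a_{y'}^*a_{y'}\,dy'=g$ and
$a(f)a^*(f)=a^*(f)a(f)+\hbar\|f\|^2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prp-merle}]
We consider $t>0$; the case $t<0$ is identical. Let $S:=S_1+e^{i\theta}S_2$. We solve
\[
f(t)=i\int_0^te^{i(t-t')\Delta}\big(|S+f|^2(S+f)-|S_1|^2S_1-e^{i\theta}|S_2|^2S_2\big)(t')\,dt'
\]
in the set of continuous functions with $\|f(t)\|_{6,t}\leq e^{-R/(2t)}$. By scaling,
$\|f_1f_2f_3\|_{6,t}\leq Ct^{-2}\prod_i\|f_i\|_{6,t}$ and $\|S\|_{6,t}\leq C$.
All derivatives of $Q$ are $O(e^{-3|y|/4})$. Hence, for $f=0$, the expression in parentheses has norm at most
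$Ct'^{-2}e^{-R/(2t')}$. Finally, $\|\cdot\|_{6,t}\leq(t/t')^6\|\cdot\|_{6,t'}$ for $t'\leq t$, and
\[
\int_0^t(t/t')^6\,t'^{-2}e^{-R/(2t')}\,dt'\leq CR^{-1}e^{-R/(2t)}\,.
\]
For $R$ large, the map is therefore a contraction of this set, uniformly in $\theta$. This gives existence,
uniqueness, and continuity in $\theta$ of $u_\theta=S+f$. Its mass is found by letting $t\to0$.
\end{proof}

\end{document}
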